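\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ny}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\nm}[1]{\|{#1}\|}
\newcommand{\diam}{\operatorname{diam}}
\def\Si{Sierpi\'nski}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Uncertainty principle and conformal dimension]{Sharp uncertainty principle for fractals and conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many functions with bounded spectrum can be concentrated in a ball of a space with a sub-Gaussian heat kernel. Beyond the Nyquist number, the eigenvalues of the Landau--Pollak--Slepian concentration operator are at most $\exp(-n^{1/Q-o(1)})$, where $Q$ is the Ahlfors regular conformal dimension. On every planar \Si\ carpet we prove the matching lower bound, and we show that the harmonic functions of growth order $m$ form a space of dimension $m^{Q-1+o(1)}$. As a consequence of the upper bound, the classical spectral inequality fails on every compact space of this kind whose conformal dimension is less than its Hausdorff dimension.
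\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The weak uncertainty inequality of Okoudjou and Strichartz \cite{OS}, which Okoudjou, Saloff-Coste and Teplyaev \cite{OST} extended to a large class of metric measure spaces, says that a function concentrated in a small ball has large energy. It gives no information once the ball is larger than the wavelength, and this is the range in which fractals differ from Euclidean space. The \Si\ gasket has eigenfunctions that vanish outside arbitrarily small cells \cite{FS,BaKi} (see also \cite{AT}), and \cite{OST} points to them as an obstruction to a stronger principle. On the \Si\ carpet the eigenfunctions can be computed only numerically \cite{BKS}. In this paper we determine the sharp exponent for joint localization in space and frequency on planar carpets. It turns out to be given by the conformal dimension.

To say what is being measured, we recall the form of the uncertainty principle due to Landau, Pollak and Slepian \cite{SP,LP}. Among the functions on $\R$ with frequencies in $[-W,W]$, about $2WT$ orthogonal ones can be concentrated in an interval of length $T$. Past this Nyquist number, the best possible concentration $\sigma_n$ of the $n$th function falls quickly, and $\log(1/\sigma_n)$ is eventually of order $n\log n$ \cite{Wi}. In $\R^d$ one has
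$$\sigma_n=\exp\big(-n^{1/d+o(1)}\big).$$

We consider a metric measure space $(X,d,\mu)$ with a Laplacian $\Delta$. Let $P_\lambda$ be the spectral projection of $-\Delta$ on $[0,\lambda]$, and let $PW_\lambda$ be its range. For a ball $B$ put
\begin{equation}\label{sigma}
\sigma_n(B,\lambda)=\sup_{\substack{V\subset PW_\lambda\\ \dim V=n}}\ \min_{0\ne f\in V}\frac{\int_B f^2\,d\mu}{\int_X f^2\,d\mu},
\end{equation}
with $\sigma_n=0$ if $n>\dim PW_\lambda$. These are the eigenvalues of $P_\lambda 1_BP_\lambda$. The weak uncertainty inequality follows from a bound on $\sigma_1$ for small balls (Remark~\ref{rem1}).

A fractal has a Hausdorff dimension $d_f$, a walk dimension $d_w$ and a spectral dimension $d_s=2d_f/d_w$. They determine the Nyquist number of a ball of radius $r$,
$$\Ny=\lambda^{d_s/2}r^{d_f},$$
and a scaling argument suggests that $d_f$ should replace $d$ in the decay of $\sigma_n$. This is false. The correct exponent is the Ahlfors regular conformal dimension $Q$, which is the infimum of the dimensions of the Ahlfors regular metrics quasisymmetric to $d$. Our main result, Theorem~\ref{carpet}, states that on every unbounded planar \Si\ carpet
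\begin{equation}\label{mainest}
\sigma_n(B,\lambda)=\exp\big(-n^{1/Q+o(1)}\big)\qquad\text{as } n\to\infty,
\end{equation}
uniformly in the range $n\geq C_0\Ny$, $\Ny\geq1$. The upper bound holds on all Ahlfors regular spaces with a sub-Gaussian heat kernel (Theorem~\ref{upper}). For the standard carpet $d_f=1.89\ldots$, while $Q$ is an unknown number between $1.76$ and $1.81$ \cite{Kw}. The descriptions of $Q$ that we know of are nonlinear, through $p$-moduli or $p$-energies \cite{BoK,Car,Kig}. Formula \eqref{mainest} reads it off the spectrum of a single linear operator.

Two other results come with the proof. The first concerns the space $\mathcal H_m$ of harmonic functions that grow at most like the $m$th power of the distance. Colding and Minicozzi \cite{CM} and Li \cite{Li} proved that $\dim\mathcal H_m\leq Cm^{d-1}$ on $d$-manifolds of nonnegative Ricci curvature. We obtain $\dim\mathcal H_m\leq m^{Q-1+o(1)}$ in general, with equality on planar carpets. The second concerns the spectral inequality $\nm f_2\leq e^{C\sqrt\lambda}\nm f_{L^2(B)}$, which holds for $f\in PW_\lambda$, $\lambda\geq1$, on compact manifolds \cite{JL}. Its natural analogue, with $\lambda^{1/d_w}$ in place of $\sqrt\lambda$, fails whenever $Q<d_f$ (Theorem~\ref{spectral}). So the gap between the two dimensions rules out the Euclidean form of the principle, whether or not the space has localized eigenfunctions.

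Section~\ref{main} contains the statements and the proofs. We first prove the upper bounds, then show how harmonic functions yield lower bounds, and finally construct the required harmonic functions on carpets. Section~\ref{examp} treats the gasket, carpets, spectral inequalities and groups, and says what remains open.

Several ideas are borrowed. The comparison of Gram determinants on nested sets comes from \cite{CM,Li,Kl}, and the use of many thin layers from \cite{BH}. Quasisymmetric changes of metric were applied to Harnack inequalities in \cite{BM}. The folding arguments of Subsection~\ref{moduli} follow Bourdon and Kleiner \cite{BoK}. The link between sign changes and growth of planar harmonic functions is classical, see \cite{NPS}. Our use of planarity at well chosen levels is closest to the work of Bou-Rabee, Cooperman and Ganguly \cite{BCG} on periodic graphs.

\section{Main results}\label{main}

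Let $(X,d)$ be a complete geodesic metric space with a measure $\mu$ such that $\mu(B(x,r))\asymp r^{d_f}$ for $0<r\leq\diam X$. Let $(\E,\F)$ be a strongly local regular Dirichlet form on $L^2(\mu)$, with generator $\Delta$, energy measures $\Gamma(f)$ and diffusion $(\xi_t)$. We write $\E(f)=\E(f,f)=\Gamma(f)(X)$. We assume that, for some $d_w\geq2$ and all $0<t\leq(\diam X)^{d_w}$, the heat kernel is bounded above and below by expressions of the form
\begin{equation}\label{hke}
Ct^{-d_s/2}\exp\Big(-c\big(d(x,y)^{d_w}/t\big)^{1/(d_w-1)}\Big).
\end{equation}
Functions are real valued. The letters $c,C$ denote positive constants that may change from line to line and may depend on the space and on the exponent $p$ below. We put
$$u^*(x,r)=\max\{|u(y)|: d(x,y)\leq r\}.$$

We use three standard consequences of \eqref{hke}; see \cite{BBK,AB,GHL}. The first combines the cutoff Sobolev and Poincar\'e inequalities.
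\begin{itemize}
\item[(H1)] There is $A_0\geq2$ with the following property. Every ball $B(x,r)$ has a cutoff $\chi\in\F$, with $0\leq\chi\leq1$, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, such that $\E(\chi)\leq Cr^{d_f-d_w}$ and
$$\int f^2\,d\Gamma(\chi)\leq C\,\Gamma(f)(B(x,A_0r))\quad\text{whenever } f\in\F_{loc},\ \int_{B(x,2r)}f\,d\mu=0.$$
\item[(H2)] If $X$ is unbounded, the exit time $\tau$ from $B(x,r)$ satisfies $\mathbb E_x\tau\leq Cr^{d_w}$ and $\mathbb P_x(\tau\leq t)\leq C\exp(-c(r^{d_w}/t)^{1/(d_w-1)})$.
\item[(H3)] If $h$ is harmonic in $B(x,2r)$, then $h^*(x,r)\leq Cr^{-d_f/2}\nm h_{L^2(B(x,2r))}$. A locally bounded sequence of harmonic functions has a subsequence that converges locally uniformly to a harmonic function.
\end{itemize}

A metric $\theta$ on $X$ is \emph{quasisymmetric} to $d$ if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $\theta(x,y)/\theta(x,z)\leq\eta(d(x,y)/d(x,z))$ for all $x,y,z$ with $x\neq z$. The number $Q\in[1,d_f]$ is the infimum of the $p$ for which some such $\theta$ is Ahlfors $p$-regular \cite{MT}.

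\subsection{Uncertainty principle and conformal dimension}\label{confdim}

\begin{thm}\label{upper}
There are constants $c_0,C_0>0$, and for every $p>Q$ a constant $c>0$, such that the following holds. Let $B$ be a ball of radius $r\leq\frac18\diam X$, and let $\Ny=\lambda^{d_s/2}r^{d_f}\geq1$. Then
\begin{align}
\sigma_n(B,\lambda)&\geq \tfrac12 &&\text{for } n\leq c_0\Ny,\label{before}\\
\sigma_n(B,\lambda)&\leq 16\exp(-cn^{1/p}) &&\text{for } n\geq C_0\Ny.\label{after}
\end{align}
\end{thm}

The proof rests on an estimate for a triangular system. Let $\lambda\geq0$, let $J\geq1$ be an integer, and consider vectors $F=(F_0,\dots,F_{J-1})$ of functions in $\F_{loc}$ that satisfy
\begin{equation}\label{system}
(\lambda-\Delta)F_j=\tfrac\lambda2F_{j+1}\quad\text{weakly in } 2B,\qquad 0\leq j<J,
\end{equation}
where $F_J=0$. For an open set $U$ put
$$q_U(F)=\sum_{j<J}\Big(\Gamma(F_j)(U)+\lambda\int_UF_j^2\,d\mu\Big).$$

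\begin{prop}\label{layers}
Let $p>Q$. There are $\beta\in(0,1)$ and $C$, independent of $B,\lambda,J$, with the following property. If $B$ has radius at most $\frac18\diam X$, and a solution $F$ of \eqref{system} depends linearly on a parameter in $\R^D$, then for every integer $k\geq1$
$$\det q_B\leq\beta^{\,kD-CJk^p}\det q_{2B}.$$
Here $q_B$ and $q_{2B}$ are viewed as quadratic forms on $\R^D$.
\end{prop}

\begin{proof}
Choose a metric $\theta$ that is quasisymmetric to $d$ and Ahlfors regular of dimension at most $p$. Let $\delta=\theta(B,X\setminus2B)$. If $y\in B$, $y'\in2B$ and $w\notin 2B$, then $\theta(y,y')\leq\eta(3)\theta(y,w)$. Hence the $\theta$-diameter of $2B$ is at most $2\eta(3)\delta$. Put $U_0=B$ and
$$U_{i+1}=\{y:\theta(y,B)<(i+1)\delta/k\},\qquad \Sigma_i=\{y:\theta(y,B)=(i+\tfrac12)\delta/k\}$$
for $0\leq i<k$. Then $U_k\subset 2B$.

Let $\varepsilon=\delta/(C_1k)$ with $C_1$ large, and let $Z_i$ be a maximal subset of $\Sigma_i$ that is $\varepsilon$-separated for $\theta$. The union of the $Z_i$ is $\varepsilon$-separated, so
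\begin{equation}\label{netcount}
\sum_{i<k}|Z_i|\leq Ck^p.
\end{equation}
For $z\in Z_i$ let $r_z=2\max\{d(z,y):\theta(z,y)\leq\varepsilon\}$. The balls $B(z,r_z)$ cover $\Sigma_i$. By quasisymmetry, $\theta(z,\cdot)\leq\eta(2A_0)\varepsilon$ on $B(z,A_0r_z)$. So the balls $B(z,A_0r_z)$ have bounded overlap, and they lie in $U_{i+1}\setminus U_i$ if $C_1>2\eta(2A_0)$.

Fix $i$, and let $\chi_z$ be the cutoff of $B(z,r_z)$ from (H1). Define $\chi=1$ where $\theta(\cdot,B)\leq(i+\frac12)\delta/k$, and $\chi=\max_{z\in Z_i}\chi_z$ elsewhere. The two definitions agree near $\Sigma_i$. Thus $\chi\in\F$ is supported in $2B$, and $\Gamma(\chi)\leq\sum_z\Gamma(\chi_z)$. Testing \eqref{system} with $\chi^2F_j$ gives
\begin{equation}\label{cacc}
\E(\chi F_j)+\lambda\nm{\chi F_j}_2^2=\tfrac\lambda2\langle\chi F_{j+1},\chi F_j\rangle+\int F_j^2\,d\Gamma(\chi).
\end{equation}
We sum over $j$ and use the Cauchy--Schwarz inequality to get
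$$q_{U_i}(F)\leq2\sum_j\int F_j^2\,d\Gamma(\chi).$$
Suppose that every $F_j$ has mean zero on every ball $B(z,2r_z)$, $z\in Z_i$. Then (H1) bounds the right side by $C(q_{U_{i+1}}(F)-q_{U_i}(F))$. Hence $q_{U_i}\leq\beta q_{U_{i+1}}$ on a subspace of codimension at most $J|Z_i|$, where $\beta=C/(1+C)$. Since $q_{U_i}\leq q_{U_{i+1}}$ on all of $\R^D$, the min-max principle gives
$$\det q_{U_i}\leq\beta^{D-J|Z_i|}\det q_{U_{i+1}}.$$
We multiply these inequalities and use \eqref{netcount}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $s=C\lambda^{-1/d_w}$ with $C$ large. If $c_0$ is small and $1\leq n\leq c_0\Ny$, then $B$ contains $n$ disjoint balls of radius $2s$. By (H1), every $\varphi$ in the span of the corresponding cutoffs satisfies $\E(\varphi)\leq\frac\lambda2\nm\varphi_2^2$. So $f=P_\lambda\varphi$ has $\nm f_2^2\geq\frac12\nm\varphi_2^2$. Since $\nm f_2^2=\langle f,\varphi\rangle\leq\nm f_{L^2(B)}\nm\varphi_2$, we obtain \eqref{before}.

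To prove \eqref{after}, let $\Delta_0$ be the Dirichlet Laplacian of $2B$, and put
$$R=(1-\Delta/\lambda)^{-1},\qquad R_0=(1-\Delta_0/\lambda)^{-1}.$$
By \eqref{hke}, the number $n_0$ of eigenvalues of $-\Delta_0$ in $[0,3\lambda]$ satisfies
$$n_0\leq e\operatorname{tr}e^{\Delta_0/3\lambda}\leq\tfrac12C_0\Ny,$$
where $C_0$ does not depend on $p$. Fix $J\geq1$. For $f\in PW_\lambda$ let $g=(1-\Delta/\lambda)^Jf$, so that $\nm g_2\leq2^J\nm f_2$. Define
$$F_j=2^j\big(R^{J-j}g-R_0^{J-j}(1_{2B}g)\big),\qquad0\leq j<J.$$
This vector solves \eqref{system}. For every $\psi\in L^2$ we have $\E(R\psi)+\lambda\nm{R\psi}_2^2\leq\lambda\nm\psi_2^2$, and the same holds for $R_0$. Therefore
$$q_{2B}(F)\leq2\lambda\,16^J\nm f_2^2.$$

Choose $k\asymp J$ such that $2\beta^{k/2}16^J\leq4^{-J}$. Let $D=\lceil2CJk^{p-1}\rceil$, with $C$ as in Proposition~\ref{layers}, so that $D\leq C'J^p$. Let $V\subset PW_\lambda$ have dimension at least $n_0+D$. It has a $D$-dimensional subspace on which $1_{2B}g$ is orthogonal to the first $n_0$ eigenfunctions of $\Delta_0$. On this subspace
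$$\nm{R_0^J(1_{2B}g)}_2\leq4^{-J}\nm g_2\leq2^{-J}\nm f_2,$$
and $\det q_B\leq\beta^{kD/2}\det q_{2B}$ by Proposition~\ref{layers}. Hence it contains an $f\neq0$ with
$$\lambda\nm{F_0}^2_{L^2(B)}\leq q_B(F)\leq\beta^{k/2}q_{2B}(F)\leq\lambda4^{-J}\nm f_2^2.$$
Since $f=F_0+R_0^J(1_{2B}g)$, we get $\nm f_{L^2(B)}\leq2^{1-J}\nm f_2$.

We have shown that $\sigma_n\leq4^{1-J}$ for $n\geq n_0+C'J^p$, and this is trivial for $J=0$. For $n\geq C_0\Ny$ we take $J=\lfloor(n/2C')^{1/p}\rfloor$.
\end{proof}

The same proposition applies to harmonic functions. For unbounded $X$, fix $x_0\in X$, and let $\mathcal H_m$ be the space of harmonic functions on $X$ with $h^*(x_0,r)=O(r^m)$ as $r\to\infty$.

\begin{thm}\label{harm}
If $X$ is unbounded and $p>Q$, then $\dim\mathcal H_m\leq Cm^{p-1}$ for all $m\geq1$.
\end{thm}

\begin{proof}
Let $V\subset\mathcal H_m$ have dimension $D<\infty$ and contain no nonzero constant. The form $q_r(h)=\Gamma(h)(B(x_0,r))$ is positive definite on $V$ for large $r$. By (H1) and \eqref{cacc} with $\lambda=0$, we have $\det q_r=O(r^{(2m+d_f)D})$. Apply Proposition~\ref{layers}, with $\lambda=0$ and $J=1$, at the radii $r,2r,4r,\dots$. This gives
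$$\beta^{\,Ck^p-kD}\leq2^{(2m+d_f)D}$$
for all $k$. Choose $k\asymp m$ with $\beta^{-k/2}\geq2^{2m+d_f}$. Then $D\leq2Ck^{p-1}$.
\end{proof}

\begin{rem}\label{rem1}
\noindent (a) The metric $\theta$ is used only on a fixed multiple of $B$, and the constants do not change when $\theta$ is rescaled. So if $X=\bigcup_j\ell^jK$ is the blow-up of a gasket or a carpet $K$, both theorems hold with $Q$ equal to the conformal dimension of $K$. We use this value of $Q$ for such spaces.

\noindent (b) On an unbounded space, \eqref{hke} gives $\sigma_1\leq\operatorname{tr}(P_\lambda1_BP_\lambda)\leq C\Ny$ for all $B$ and $\lambda$. Let $\nm u_2=1$ and $v=\iint d(x,y)^{d_w}u(x)^2u(y)^2\,d\mu\,d\mu$. By Chebyshev's inequality, $u$ is within $\frac14$ of $PW_\lambda$ for $\lambda=16\E(u)$, and within $\frac14$ of $L^2(B)$ for some ball with $r^{d_w}=16v$. Hence $\sigma_1\geq\frac14$, and so $v\,\E(u)\geq c$. This is the weak uncertainty inequality of \cite{OST}.
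\end{rem}

\subsection{Uncertainty principle and harmonic functions}\label{harmonic}

We now turn to lower bounds. The next theorem shows that each harmonic function of growth order $m$ accounts for about $m$ concentrated functions in $PW_\lambda$.

\begin{thm}\label{lower}
Let $X$ be unbounded and $\lambda>0$. There is $C$, depending on $X$ and $\lambda$, with the following property. Let $x_0\in X$ and let $m\geq C$ be an integer. Suppose that $V$ is an $N$-dimensional space of harmonic functions on $X$ such that
\begin{equation}\label{doubling}
h^*(x_0,2r)\leq e^mh^*(x_0,r)\qquad\text{for all } h\in V,\ r>0.
\end{equation}
Then $\sigma_n(B(x_0,1),\lambda)\geq\exp(-Cm\log m)$ for all $n\leq Nm/2$.
\end{thm}

\begin{proof}
Put $B=B(x_0,1)$, $B'=B(x_0,\frac12)$ and $\Omega=B(x_0,m^5)$, and let $\tau$ be the exit time from $\Omega$. The symbol $\Theta$ stands for any quantity of the form $\exp(Cm\log m)$. We give $V$ the norm of $L^2(B')$. By \eqref{doubling} and (H3) this is indeed a norm, and $h^*(x_0,m^5)\leq\Theta\nm h$. We give $V^m$ the direct sum Hilbert norm.

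For $\hh=(h_0,\dots,h_{m-1})\in V^m$ and $x\in\Omega$ define a polynomial in $t$ by
$$W(t,x)=\mathbb E_x\sum_{j<m}\frac{(\tau-t)^j}{j!}\,h_j(\xi_\tau)=\sum_{k<m}\frac{(-t)^k}{k!}\,w_k(x).$$
Since $h_k$ is harmonic,
\begin{equation}\label{triang}
w_k(x)=h_k(x)+\sum_{j>k}\mathbb E_x\Big[\frac{\tau^{j-k}}{(j-k)!}\,h_j(\xi_\tau)\Big].
\end{equation}
By (H2) and Kac's moment formula, $\mathbb E_x\tau^j\leq j!\,(Cm^{5d_w})^j$. Hence $|w_k|\leq\Theta\nm\hh$ on $\Omega$. Let $w=w_0$, extended by zero outside $\Omega$. The Markov property shows that $\mathbb E_x[w(\xi_t);t<\tau]$ is the part of the expectation $W(t,x)$ that comes from the event $\{t<\tau\}$. So, by (H2),
\begin{equation}\label{caloric}
|e^{t\Delta}w(x)-W(t,x)|\leq\Theta\nm\hh\,\mathbb P_x(\tau\leq t)\leq e^{-m^2}\nm\hh
\end{equation}
for $x\in B$ and $0\leq t\leq m^3$, provided $m$ is large.

First we approximate $w$ on $B$ by the function
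$$f=P_\lambda\big(1-(1-e^{m^2\Delta})^m\big)w\in PW_\lambda.$$
We have $\nm f_2\leq\nm w_2\leq\Theta\nm\hh$. The $m$th finite difference of $W(\cdot,x)$ vanishes, so \eqref{caloric} gives $|(1-e^{m^2\Delta})^mw|\leq2^me^{-m^2}\nm\hh$ on $B$. Also $0\leq1-(1-e^{-m^2\zeta})^m\leq me^{-m^2\lambda}$ for $\zeta\geq\lambda$. Therefore
\begin{equation}\label{approx}
\nm{f-w}_{L^2(B)}\leq e^{-cm^2}\nm\hh.
\end{equation}

Next we recover the $w_k$ from the restriction of $w$ to $B$. Let $t_0=m^{-3d_w}$. For $t\leq t_0$, (H2) gives $|e^{t\Delta}(1_{X\setminus B}w)|\leq e^{-m^2}\nm\hh$ on $B'$. Together with \eqref{caloric}, this shows that
$$\nm{W(t,\cdot)}_{L^2(B')}\leq\nm w_{L^2(B)}+Ce^{-m^2}\nm\hh,\qquad 0\leq t\leq t_0.$$
By Markov's inequality, the $k$th derivative at $0$ of a polynomial of degree less than $m$ is at most $(2m^2/t_0)^k$ times its maximum modulus on $[0,t_0]$. We apply this to the inner products of $W(t,\cdot)$ with unit vectors of $L^2(B')$, and use \eqref{approx}. This yields
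\begin{equation}\label{inverse}
\nm{w_k}_{L^2(B')}\leq\Theta\big(\nm f_{L^2(B)}+e^{-cm^2}\nm\hh\big),\qquad k<m.
\end{equation}

Finally, let $\Pi$ be the orthogonal projection of $L^2(B')$ onto $V$, and define $\mathcal T:V^m\to V^m$ by $\mathcal T\hh=(\Pi w_k)_{k<m}$. By \eqref{triang}, $\mathcal T$ is block triangular with identity blocks on the diagonal. So the product of its singular values is $1$. All of them are at most $\Theta$, so at least half of them are at least $1/\Theta$. Thus $\nm\hh\leq\Theta\nm{\mathcal T\hh}$ on a subspace of dimension at least $Nm/2$. On this subspace, \eqref{inverse} gives $\nm\hh\leq\Theta\nm f_{L^2(B)}$ for large $m$. In particular $\hh\mapsto f$ is injective there, and $\nm f_2\leq\Theta\nm f_{L^2(B)}$.
\end{proof}

\subsection{Sharp uncertainty principle on planar carpets}\label{planar}

Divide the unit square into $\ell^2$ equal squares, where $\ell\geq3$, and keep some but not all of them. We require that the kept family is invariant under the symmetries of the square, has connected union, and contains all the squares along the boundary. We also require that no $2\times2$ block has exactly two kept squares in diagonal position. Iterating this pattern produces a \emph{planar \Si\ carpet} $K$. The unbounded carpet is $K_\infty=\bigcup_{j\geq0}\ell^jK$.

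Both spaces carry the geodesic metric $d$, which is comparable to the Euclidean one, and the Hausdorff measure $\mu$. Both carry a canonical self-similar Dirichlet form that satisfies \eqref{hke}; see \cite{BB,KZ,BBKT} and the summary in \cite{Kaj}. Let $Q$ be the conformal dimension of $K$. Since $K$ contains the product of an interval and a self-similar Cantor set, $Q\geq1+\log2/\log\ell>1$ \cite{MT}.

\begin{thm}\label{carpet}
Let $X=K_\infty$ and $1<p<Q<p'$. There are $c,C>0$ such that, for every ball $B$ of radius $r$ and every $\lambda$ with $\Ny=\lambda^{d_s/2}r^{d_f}\geq1$,
$$\exp(-Cn^{1/p})\leq\sigma_n(B,\lambda)\leq16\exp(-cn^{1/p'})\qquad\text{for all } n\geq C_0\Ny.$$
Moreover, $cm^{p-1}\leq\dim\mathcal H_m\leq Cm^{p'-1}$ for all $m\geq1$. In particular,
$$\lim_{n\to\infty}\frac{\log n}{\log\log(1/\sigma_n)}=Q=1+\lim_{m\to\infty}\frac{\log\dim\mathcal H_m}{\log m}.$$
\end{thm}

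For planar carpets $\alpha=d_w-d_f$ is positive, because $d_f<2$. The Poincar\'e inequality then implies that the functions in $\F$ are continuous and that
\begin{equation}\label{morrey}
|f(x)-f(y)|^2\leq Cd(x,y)^\alpha\E(f).
\end{equation}
Hence any function on a nonempty finite set $Y\subset K$ has a unique extension in $\F$ that is harmonic in $K\setminus Y$. We denote the space of these extensions by $\mathcal H(Y)$. The following estimate is proved in Subsections~\ref{moduli} and~\ref{levels}.

\begin{prop}\label{key}
Let $1<p<Q$. There are constants $C$ and $C_2$ with the following property. If $Y\subset K$ has $N\geq1$ points, $u\in\mathcal H(Y)$ and $B(x,C_2r)\cap Y=\emptyset$, then
$$u^*(x,2r)\leq\exp\big(CN^{1/(p-1)}\big)\,u^*(x,r).$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{carpet}]
The upper bounds are Theorems~\ref{upper} and~\ref{harm}. For the lower bounds, note first that a nonzero $u\in\mathcal H(Y)$ cannot vanish on a ball. Indeed, Proposition~\ref{key} shows that the interior of the zero set of $u$ is relatively closed in $K\setminus Y$, and $K\setminus Y$ is connected by Lemma~\ref{annuli} below.

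Fix $x_0\in X$ and $N\geq1$. For large $j$ choose $N$ points on the right side of $\ell^jK$, and let $V_j$ be the corresponding rescaled space $\mathcal H(Y)$. Its elements are harmonic in the ball $B(x_0,c\ell^j)$ of $X$. By Proposition~\ref{key} they satisfy \eqref{doubling} for $r\leq c'\ell^j$, with $m=CN^{1/(p-1)}$. By the first paragraph, $V_j$ has a basis of $N$ functions that are orthonormal in $L^2(B(x_0,1))$. By (H3) and \eqref{doubling} these bases are locally bounded, uniformly in $j$, so they converge along a subsequence. The limits are again orthonormal. They span an $N$-dimensional space $V$ of harmonic functions on $X$ that satisfies \eqref{doubling} for every $m\geq CN^{1/(p-1)}$. Since $V\subset\mathcal H_{m/\log2}$, the lower bound for $\dim\mathcal H_m$ follows.

The dilation by $\ell$ preserves $X$ and rescales $\Delta$ by the factor $\ell^{d_w}$. So to bound $\sigma_n$ we may assume that $B=B(x_0,r)$ with $1\leq r<\ell$. Then $\lambda\geq\ell^{-d_w}$, and \eqref{sigma} gives $\sigma_n(B,\lambda)\geq\sigma_n(B(x_0,1),\ell^{-d_w})$. Apply Theorem~\ref{lower} to $V$, with $N=\lceil n^{1-1/p}\rceil$ and $m=\lceil C'n^{1/p}\rceil$ for a large constant $C'$. We obtain
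$$\sigma_n(B,\lambda)\geq\exp\big(-Cn^{1/p}\log(2n)\big).$$
Since $p<Q$ is arbitrary, the logarithm can be dropped.
\end{proof}

\subsection{Moduli of paths on planar carpets}\label{moduli}

A \emph{cell of generation $j$} is one of the copies of $K$ of side $\ell^{-j}$ that make up $K$. Each cell contains the perimeter of its square. We call a family of cells of one generation \emph{connected} if any two members are linked by a chain in the family in which consecutive cells share a side. The conditions on the pattern imply, by induction on $j$, that the cells of generation $j$ containing a given point form a connected family. The same is therefore true of the cells that meet a given path.

\begin{lem}\label{annuli}
There is $\kappa\geq8$ such that any two points at distance $s\leq1$ from a point $x\in K$ are joined by a path on which $2s/\kappa\leq d(x,\cdot)\leq\kappa s/2$. In particular, no finite set disconnects $K$.
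\end{lem}

\begin{proof}
Choose $j$ with $\ell^{-j}\asymp s$ such that the cells of generation $j$ have diameter at most $s/4$. The cells that meet the two geodesics from $x$ to the given points form a connected family. Remove from their perimeters the open square of side $\frac12\ell^{-j}$ centered at $x$. Each perimeter stays connected, and no common side is removed entirely, so what remains is connected. Join each of the two points to the perimeter of its cell, within that cell.
\end{proof}

We write $\A(x,s)=\{y:s/\kappa<d(x,y)<\kappa s\}$. The annuli $\A(x,\kappa^{-2i}s)$, $i\geq0$, are pairwise disjoint.

A \emph{weight of generation $k$} is a nonnegative function $\rho$ on the cells of generation $k$. Its $\ell^p$ norm is $\nm\rho_p$, and the \emph{length} $\rho(T)$ of a set $T$ is the sum of $\rho$ over the cells that meet $T$. The restriction of $\rho$ to a set keeps the cells contained in that set. A \emph{crossing} is a path in $K$ from the left side to the right side. Put
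$$M_p(k)=\min\{\nm\rho_p^p:\ \rho(\gamma)\geq1\text{ for every crossing }\gamma\},$$
where $\rho$ ranges over the weights of generation $k$. We call a path \emph{$j$-long} if one of its coordinate projections has length at least $2\ell^{-j}$.

\begin{lem}\label{fold}
Let $0\leq j\leq k$.

\noindent{\rm(a)} There is a weight of generation $k$ that gives length at least $1$ to every $j$-long path, and whose restriction to each cell of generation $j$ has norm at most $2M_p(k-j)^{1/p}$.

\noindent{\rm(b)} Let $\mathcal C$ be a connected family of cells of generation $j$, and let $\rho$ be a weight of generation $k$. Let $\rho'$ be its restriction to the union of the cells of generation $j$ that meet a member of $\mathcal C$. There is a path $T$ in the union of $\mathcal C$ such that
\begin{equation}\label{short}
\rho(T)\leq C\nm{\rho'}_pM_p(k-j)^{-1/p},
\end{equation}
where $C$ depends only on $|\mathcal C|$. It crosses each cell of $\mathcal C$ both horizontally and vertically. It meets every $j$-long path that meets no cell of generation $j$ outside $\mathcal C$.

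\noindent{\rm(c)} Let $s\leq1$, and let $E,F$ be paths that start at distance $s$ from $x$ and reach distance $2s$. Let $j=j(s)$ be the first generation with $\ell^{-j}\leq c_1s$, where $c_1\leq\frac12$ is a small constant. For every weight $\rho$ of generation $k$ there is a path $T\subset\A(x,s)$ that meets $E$ and $F$, crosses a cell of generation $j$, and satisfies \eqref{short} with $\rho'$ the restriction of $\rho$ to $\A(x,s)$.
\end{lem}

\begin{proof}
Define the folding map
$$\pi(x_1,x_2)=\big(\operatorname{dist}(\ell^jx_1,2\mathbb Z),\operatorname{dist}(\ell^jx_2,2\mathbb Z)\big).$$
It maps each cell of generation $j$ onto $K$ by a similarity. Let $\iota(x_1,x_2)=(x_2,x_1)$.

(a) Let $\rho_0$ be optimal for $M_p(k-j)$. If $\gamma$ is $j$-long, then $\pi(\gamma)$ or $\iota\pi(\gamma)$ contains a crossing. So $(\rho_0+\rho_0\circ\iota)\circ\pi$ has the required properties.

(b) Let $\tilde\rho$ be the sum of the images of $\rho'$ under $\pi$ and under $\iota\pi$. Then $\nm{\tilde\rho}_p\leq C\nm{\rho'}_p$. By the definition of $M_p$, some crossing $\gamma$ has $\tilde\rho(\gamma)\leq\nm{\tilde\rho}_pM_p(k-j)^{-1/p}$. Let $T$ be the part of $\pi^{-1}(\gamma\cup\iota\gamma)$ that lies in the cells of $\mathcal C$. Then $\rho(T)\leq\tilde\rho(\gamma)$.

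A horizontal and a vertical crossing of a square intersect, so $\gamma\cup\iota\gamma$ is connected and meets all four sides. Its copies in two cells with a common side are mirror images and meet on that side. Hence $T$ is a connected finite union of paths, and it can be traversed by a single path.

A $j$-long path crosses a full row or column of the grid of mesh $\ell^{-j}$. The set $\pi^{-1}(\gamma\cup\iota\gamma)$ contains a path that runs along the whole of this row or column, so the two intersect. By assumption the intersection lies in a cell of $\mathcal C$.

(c) Join the starting points of $E$ and $F$ as in Lemma~\ref{annuli}. Add the initial parts of $E$ and $F$, each up to distance $s/\kappa$ from its starting point. Let $\mathcal C$ consist of the cells of generation $j$ that meet the resulting path. If $c_1$ is small, the two initial parts are $j$-long, and the cells of $\mathcal C$ and their neighbors lie in $\A(x,s)$. Also $|\mathcal C|\leq C$. Now apply (b).
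\end{proof}

The conformal dimension enters the lower bound through a theorem of Keith and Kleiner and of Carrasco Piaggio \cite{Car}; see also \cite{BoK,Kig}. For the self-similar space $K$ it gives the following. If $p<Q$ and $\delta>0$ is small, then $\nm\rho_p$ is bounded away from zero over all weights $\rho$, of any generation, that give length at least $1$ to every path of diameter at least $\delta$. By Lemma~\ref{fold}(a) with a fixed large $j$, this implies
\begin{equation}\label{critical}
\inf_kM_p(k)>0\qquad\text{for } 1<p<Q.
\end{equation}
We need a stronger statement.

\begin{lem}\label{growth}
If $1<p<Q$, there is $\nu>1$ such that $M_p(k-j)\leq C\nu^{-j}M_p(k)$ for all $0\leq j\leq k$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{super}
M_p(j)\,M_p(k-j)\leq CM_p(k).
\end{equation}
Let $\rho$ be optimal for $M_p(k)$. For each cell $S$ of generation $j$, apply Lemma~\ref{fold}(b) to the family made of $S$ and the cells that share a side with it. Call the resulting path $T_S$. If $S$ and $S'$ share a side, then $T_S$ and $T_{S'}$ both cross $S$ in both directions, so they meet. Hence, for any crossing $\gamma$, the union of the $T_S$ over the cells $S$ that meet $\gamma$ contains a crossing. So the weight $S\mapsto\rho(T_S)$ is admissible for $M_p(j)$, and \eqref{super} follows from \eqref{short}.

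Next we show that the optimal $\rho$ satisfies
\begin{equation}\label{flat}
\max\rho\leq C\big(M_p(k)/k\big)^{1/p}
\end{equation}
for large $k$. Let $S$ be a cell of generation $k$ with $\rho(S)>0$, and let $x\in S$. By optimality, some crossing $\gamma$ meets $S$ and has $\rho(\gamma)=1$. There are at least $ck$ radii $s=\kappa^{-2i}$, $i\geq1$, with $s>\diam S$ and $j(s)\leq k$. For one of them the restriction $\rho'$ of $\rho$ to $\A(x,s)$ has $\nm{\rho'}_p^p\leq CM_p(k)/k$.

Let $\gamma^-$ be the part of $\gamma$ up to its first point at distance $s$ from $x$; if $\gamma$ starts in $B(x,s)$, let $\gamma^-$ be empty. Define $\gamma^+$ in the same way from the other end. The union of $\gamma^-$ and the left side of $K$ contains a path $E$ as in Lemma~\ref{fold}(c). The union of $\gamma^+$ and the right side contains such a path $F$. If $T$ is given by that lemma, then $\gamma^-\cup T\cup\gamma^+$ contains a crossing. Since $\gamma^\pm$ miss $S$, we get $1\leq1-\rho(S)+\rho(T)$. Now \eqref{flat} follows from \eqref{short} and \eqref{critical}.

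Take $p<p_1<Q$. By \eqref{critical} and \eqref{flat},
$$c\leq M_{p_1}(k)\leq(\max\rho)^{p_1-p}M_p(k)\leq Ck^{1-p_1/p}M_p(k)^{p_1/p}.$$
Hence $M_p(k)\to\infty$. Iterating \eqref{super} with a fixed large $j$ now gives $M_p(k)\geq c\nu^k$ for some $\nu>1$. One more application of \eqref{super} finishes the proof.
\end{proof}

\subsection{Level sets of harmonic functions}\label{levels}

Suppose that finitely many disjoint, compact, path connected subsets of $K$ are given. We say that a point $z$ outside them \emph{sees} one of them \emph{in} an open set $O$ if some path in $O$ leads from $z$ to that set and meets the given sets only at its endpoint.

\begin{lem}\label{planarity}
Let $O_1,\dots,O_k$ be disjoint open sets, and let $z_i\in O_i$ lie outside the given sets. The bipartite graph that joins each $z_i$ to the sets it sees in $O_i$ is planar. In particular, if there are at most $N$ given sets and each $z_i$ sees at least three, then $k\leq2N$.
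\end{lem}

\begin{proof}
From the paths issuing from $z_i$, extract a tree of arcs in $O_i$ that has one leaf on each set seen from $z_i$ and otherwise avoids the given sets. In each given set choose a tree of arcs that contains the leaves lying on that set. Together these trees form a plane graph, and our graph is a minor of it. A simple planar bipartite graph has at most twice as many edges as vertices, so $3k\leq2(k+N)$.
\end{proof}

From now on $|Y|=N$ and $u\in\mathcal H(Y)$. Let $t\in\R$. By the maximum principle, each component of the open set $\{|u|>e^t\}$ meets $Y$. So there are at most $N$ components, and any point where $|u|>e^t$ is joined to $Y$ by a path on which $|u|>e^t$.

In each component, the points where $|u|\geq2e^t$ form a compact set. We cover it by finitely many closed balls inside the component and join these by paths in the component. The resulting compact, path connected sets are the \emph{cores of level $t$}. A core is positive or negative according to the sign of $u$ on it.

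We also need a hitting estimate. If $d(y,y')\leq\delta<R/2$, then
\begin{equation}\label{hit}
\mathbb P_y\big(\xi\text{ leaves } B(y,R)\text{ before it hits } y'\big)\leq C(\delta/R)^{\alpha/2}.
\end{equation}
Indeed, as a function of the starting point, this probability minimizes the energy among the functions equal to $0$ at $y'$ and to $1$ outside $B(y,R)$. Its energy is at most $CR^{-\alpha}$ by (H1), and \eqref{morrey} applies.

The next lemma says that a sharp jump of $|u|$ across a level forces the level set to branch.

\begin{lem}\label{branch}
There is $\varepsilon_0>0$ with the following property. Let $B(z,3r)\cap Y=\emptyset$ and $u^*(z,r)=e^t$. Fix a generation whose cells have diameter at most $\varepsilon_0r$. Suppose that $\max_S|u|\notin[e^{t-2},e^{t+2}]$ for every cell $S$ of this generation that meets $B(z,2r)$. Then $z$ sees at least three cores of level $t$ in $B(z,2r)$.
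\end{lem}

\begin{proof}
Put $\delta=\varepsilon_0r$. Call one of these cells \emph{high} if $\max_S|u|>e^{t+2}$, and \emph{low} otherwise, in which case $\max_S|u|<e^{t-2}$. A point at which $u^*(z,r)$ is attained lies in a high cell. So there is $q$ with $|u(q)|>e^{t+2}$ and $r<d(z,q)\leq r+\delta$. Let $F$ be a path from $q$ to $Y$ on which $|u|>e^{t+2}$.

For $i=1,2,3$ put $s_i=\kappa^{-2i}r$ and $O_i=\A(q,s_i)\subset B(z,2r)$. Let $R=s_3/\kappa$. Let $Z$ be the part of a geodesic from $z$ to $q$ that lies at distance at least $s_3$ from $q$. On $Z$ we have $d(z,\cdot)\leq r+\delta-s_3$, while every high cell contains a point with $d(z,\cdot)>r$. So if $\varepsilon_0$ is small, then $|u|\leq e^t$ on $Z$, and every high cell is at distance greater than $R$ from $Z$.

By Lemma~\ref{annuli} there is a path $\gamma_i$ from $Z$ to $F$ whose open $R$-neighborhood lies in $O_i$. Let $q_i$ be its first point in a high cell. The earlier points lie in low cells, so $|u|\leq e^{t-2}$ on $\gamma_i$ up to and including $q_i$. The ball $B(q_i,R)$ lies in $O_i$ and misses $Z$. Some core has a point within distance $\delta$ of $q_i$.

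Run the diffusion from $q_i$ until the time $\tau$ at which it hits a core or leaves $B(q_i,R)$. Then $|u(\xi_\tau)|\leq2e^t$. By \eqref{hit}, if $\varepsilon_0$ is small, it hits a core first with probability at least $\frac9{10}$. If $q_i$ saw no negative core in $B(q_i,R)$, we would have
$$u(q_i)=\mathbb E_{q_i}u(\xi_\tau)\geq\tfrac9{10}e^t-\tfrac2{10}e^t>e^{t-2},$$
which is false. So $q_i$ sees a negative core in $B(q_i,R)$, and in the same way it sees a positive one.

The point $z$ sees all these cores in $B(z,2r)$, by following $Z$ and $\gamma_i$ to $q_i$. Suppose that it sees only two cores. Then $q_1,q_2,q_3$ all see these two. Add $Z$ to the list of given sets. Each $q_i$ still sees the two cores in $O_i$, and it sees $Z$ in $O_i$ by going backwards along $\gamma_i$. This produces the graph $K_{3,3}$ and contradicts Lemma~\ref{planarity}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
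It is enough to prove the estimate with $9r/8$ in place of $2r$, and to apply it six times. Let $a$ and $b$ satisfy
$$u^*(x,r)\leq e^a,\qquad e^b<u^*(x,9r/8),\qquad L=b-a\geq1.$$
We must show that $L\leq CN^{1/(p-1)}$.

Choose $q$ with $|u(q)|>e^b$ and $r<d(x,q)\leq9r/8$, and put $s=r/4$. If $C_2$ is large, then $s\leq1$. Let $E$ be the part of a geodesic from $q$ to $x$ that lies at distance at least $s$ from $q$. Then $u^*(z,r/8)\leq e^a$ for $z\in E$. Let $F$ be a path on which $|u|>e^b$ and which runs from distance $s$ to distance $2s$ from $q$. Let $j=j(s)$ be as in Lemma~\ref{fold}(c), and put $j_0=j+2$, so that $\ell^{-j_0}\leq r/8$.

In Steps 1--3 we consider only the cells of generation at least $j_0$ that meet $\A(q,s)$. If $C_2$ is large, they are at distance greater than $r$ from $Y$. We write $i(S)$ for the generation of $S$.

\smallskip
\noindent\emph{Step 1: steep cells.} Put
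$$\phi(z,R)=\max\big\{a,\min\{b,\log u^*(z,R)\}\big\}.$$
Since $d$ is geodesic, $\phi$ is continuous on $K\times[0,1]$. For a cell $S$ of generation $i$, let $I(S)$ be the interval of the values of $\phi$ on $S\times[\ell^{-i-1},\ell^{-i}]$, and let $S^+$ be the open $2\ell^{-i}$-neighborhood of $S$.

Fix $i_0$ such that the cells of generation $i+i_0$ have diameter at most $\varepsilon_0\ell^{-i-1}$. Call a level $t$ exceptional for $S$ if it is within $2$ of $\log\max_{S'}|u|$ for any cell $S'$ of $K$ of generation $i+i_0$ that meets $S^+$. The exceptional levels have total length at most a constant $C_3$. If $t$ is interior to $I(S)$ and not exceptional, then by Lemma~\ref{branch} some point of $S$ sees three cores of level $t$ in $S^+$.

Call $S$ \emph{steep} if $I(S)$ has length greater than $C_3+1$. There are finitely many steep cells, because $\phi$ is uniformly continuous. We apply Lemma~\ref{planarity} at each level and integrate over $t\in[a,b]$. This shows that
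\begin{equation}\label{steepcount}
\text{a family of steep cells with disjoint sets $S^+$ has at most $2NL$ members.}
\end{equation}

\smallskip
\noindent\emph{Step 2: marked cells.} Call a cell of generation $i$ \emph{marked} if $i=j_0$, or if it is within distance $\ell^{-i}$ of a steep cell of generation at least $i-2$. There are finitely many marked cells, and each generation has at most $CNL$ of them. This is clear for $i=j_0$. For $i>j_0$, select a fixed proportion of the marked cells at mutual distances at least $C\ell^{-i}$, with $C$ large. Then apply \eqref{steepcount} to the steep cells responsible for them.

\smallskip
\noindent\emph{Step 3: every path $T\subset\A(q,s)$ that meets $E$ and $F$ meets at least $cL$ marked cells.} Define a positive continuous function by
$$R(z)=\min\Big\{\ell^{-j_0},\ \min_{S'\text{ steep}}\big(\ell^{-i(S')-2}+d(z,S')\big)\Big\}.$$
For $z\in T$, choose $i$ with $\ell^{-i-1}<R(z)\leq\ell^{-i}$, and a cell $S\ni z$ of generation $i$. This cell is not steep, since otherwise $R(z)\leq\ell^{-i-2}$. It is marked, since either $i=j_0$, or the minimum is attained at a steep cell $S'$ with $i(S')\geq i-2$ and $d(z,S')\leq\ell^{-i}$. Also $\phi(z,R(z))\in I(S)$.

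The continuous function $\phi(z,R(z))$ equals $a$ on $E$ and $b$ on $F$. So $[a,b]$ is covered by the intervals $I(S)$ of the marked cells that meet $T$ and are not steep. Each of these intervals has length at most $C_3+1$, which proves the claim.

\smallskip
\noindent\emph{Step 4: a path that meets few marked cells.} Let $k$ exceed the generations of all marked cells. For a marked cell $S$ of generation $i$, take the weight of generation $k$ that Lemma~\ref{fold}(a) provides for $i$-long paths. Let $\rho_S$ be its restriction to the $C\ell^{-i}$-neighborhood of $S$. A path that meets $S$ and crosses a cell of generation $j$ has an $i$-long subpath near $S$, so its $\rho_S$-length is at least $1$.

Let $\rho$ be the sum of the $\rho_S$. Within one generation their supports have bounded overlap. So Step 2, Minkowski's inequality and Lemma~\ref{growth} give
$$\nm\rho_p\leq C\sum_{i=j_0}^k\big(NL\,M_p(k-i)\big)^{1/p}\leq C\big(NL\,M_p(k-j)\big)^{1/p}.$$
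Let $T$ be the path that Lemma~\ref{fold}(c) provides for this weight. By Step 3 and \eqref{short},
$$cL\leq\rho(T)\leq C(NL)^{1/p}.$$
Hence $L\leq CN^{1/(p-1)}$. This proves Proposition~\ref{key}, and with it Theorem~\ref{carpet}.
\end{proof}

\section{Applications and examples}\label{examp}

\subsection{Euclidean space and the \Si\ gasket}
In $\R^d$ we have $Q=d$. Theorem~\ref{upper}, together with Theorem~\ref{lower} applied to harmonic polynomials, recovers the decay $\sigma_n=\exp(-n^{1/d+o(1)})$.

On any unbounded space, Theorem~\ref{lower} applied to the constants gives $\sigma_n\geq\exp(-Cn\log n)$ for a unit ball and $n\geq2$. The unbounded \Si\ gasket satisfies \eqref{hke} by \cite{BP}, and the gasket has $Q=1$; see \cite{Car2}. Hence $\sigma_n=\exp(-n^{1+o(1)})$ on the gasket. This is the same rate as on the real line, although $d_f=\log3/\log2$.

\subsection{\Si\ carpets}
For the standard carpet, Keith and Laakso \cite{KL} proved that $Q<d_f$. Consider a ball whose radius is $k=r\lambda^{1/d_w}$ wavelengths, so that $\Ny=k^{d_f}$. By Theorems~\ref{upper} and~\ref{carpet}, as $n$ grows from $c_0\Ny$ to $C_0\Ny$, the concentration drops from at least $\frac12$ to
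$$\exp\big(-k^{d_f/Q+o(1)}\big).$$
In Euclidean space it drops only to $\exp(-k^{1+o(1)})$.

The carpets in higher dimensions, such as the Menger sponge, also satisfy \eqref{hke} \cite{BB}, so Theorems~\ref{upper}--\ref{lower} apply to them. We have not proved the matching lower bound for these spaces, since Proposition~\ref{key} depends on planarity. Nor have we determined the size of the $o(1)$ term in \eqref{mainest}.

\subsection{Spectral inequalities on compact spaces}

\begin{thm}\label{spectral}
Let $X$ be compact. There is $r_0>0$ with the following property. For every ball $B$ of radius at most $r_0$, every $p>Q$ and all large $\lambda$, some nonzero $f\in PW_\lambda$ satisfies
$$\nm f_{L^2(B)}\leq4\exp\big(-c\lambda^{d_f/(pd_w)}\big)\nm f_2.$$
Consequently, if $Q<d_f$, there is no constant $C$ such that $\nm f_2\leq\exp(C\lambda^{1/d_w})\nm f_{L^2(B)}$ for all $\lambda\geq1$ and all $f\in PW_\lambda$.
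\end{thm}

\begin{proof}
Apply \eqref{before} to a ball of radius $\frac18\diam X$. It shows that the finite number $n=\dim PW_\lambda$ is at least $c\lambda^{d_s/2}$ for large $\lambda$. Choose $r_0\leq\frac18\diam X$ with $C_0r_0^{d_f}\leq c$. Then apply \eqref{after}, with this $n$, to the ball of radius $r_0$ concentric with $B$.
\end{proof}

In particular, on the standard carpet the exponent of $\lambda$ in any spectral inequality for small balls is at least $d_s/2Q$, which is larger than $1/d_w$. We do not know whether the inequality holds with every exponent greater than $d_s/2Q$.

\subsection{Groups}
A Carnot group with a sub-Laplacian satisfies our assumptions with $d_w=2$. The first Heisenberg group has $Q=4$ \cite{MT}, while its harmonic polynomials of degree at most $m$ form a space of dimension comparable to $m^2$. So the exponent $Q-1$ of Theorem~\ref{harm} is not attained on every space, and the lower bounds of Theorem~\ref{carpet} cannot follow from the heat kernel estimate alone.

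\end{document}
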